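# Eigencones and closed chains of flags

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a complex semisimple simply connected group. The PRV components of a tensor product come from triples of flags fixed by a maximal torus, and their weights lie in a subset of positive codimension of the eigencone. We extend this picture to the whole cone. On the semistable locus of $(G/B)^3$, the relative positions of the three pairs of flags are transversal conditions. The resulting strata give log canonical centers in the spectrum of the algebra of tensor invariants. For regular weights, every invariant section on the semistable part of a closed union of strata is therefore the restriction of a tensor invariant. We deduce a PRV theorem for all rigid triples of flags, and a saturation theorem with all three relative positions constrained.

## 1 Introduction

Fix a Borel subgroup $B=TU$ of $G$. Let $W$ be the Weyl group, $Q$ the root lattice, $r$ the rank and $N=\dim G/B$. Set $X=(G/B)^3$. A triple $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ of weights defines a $G$-linearized line bundle $\mathcal L_\lambda$ on $X$. For dominant $\lambda$, set
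$$R_\lambda=\mathrm H^0(X,\mathcal L_\lambda)^G=(V_{\lambda_1}^*\otimes V_{\lambda_2}^*\otimes V_{\lambda_3}^*)^G,\qquad R=\bigoplus_\lambda R_\lambda .$$
The triples with $R_\lambda\ne0$ form the semigroup $\mathrm{LR}(G)$, which generates the eigencone.

We call $\lambda$ *regular* if each $\lambda_i$ is strictly dominant. We call it *generic* if, in addition, all $\lambda$-semistable points are stable. This last condition holds outside finitely many hyperplanes. For dominant $\lambda$, let $X_\lambda$ be the product of flag varieties on which $\mathcal L_\lambda$ descends to an ample bundle, and let $\bar x\in X_\lambda$ be the image of $x\in X$.

**The PRV conjecture.** Kumar [Ku1] and Mathieu [Ma] proved that $R_\lambda\neq0$ whenever $\sum w_i\lambda_i=0$ for some $w_i\in W$. Invariant theory easily gives an element of $R_{k\lambda}$, for large $k$, which does not vanish at $(w_1B,w_2B,w_3B)$. The difficulty is to descend to $k=1$. We ask at which other points of $X$, and along which subvarieties, this descent is possible.

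**Closed chains of flags.** For $v\in W$, let $\mathcal O_v=G\cdot(B,vB)\subset(G/B)^2$. Indices are taken modulo 3. For $\mathbf v=(v_1,v_2,v_3)\in W^3$, set $\ell(\mathbf v)=\sum\ell(v_i)$ and
$$X_{\mathbf v}=\{x:(x_i,x_{i+1})\in\mathcal O_{v_i}\ \forall i\},\qquad X_{\le\mathbf v}=\{x:(x_i,x_{i+1})\in\overline{\mathcal O_{v_i}}\ \forall i\}.$$
One or two such conditions define an iterated bundle of Schubert varieties. With three conditions the chain closes, and $X_{\le \mathbf v}$ can have excess dimension, as the small diagonal shows. We therefore work in the open set
$$X^\natural=\bigcup_{\mu\ \mathrm{regular}}X^{\rm ss}(\mu).$$
A *face* is an irreducible component of some $X_{\le\mathbf v}\cap X^\natural$. A point of $X^\natural$ is *rigid* if its orbit is open in the stratum $X_{\mathbf v}$ containing it.

**The main result.** Set $\mathcal Y=\operatorname{Spec}R$. For a union of faces $Z$, let $I_Z\subset R$ be the ideal spanned by the invariants vanishing on $Z$, and let $\hat Z\subset\mathcal Y$ be its zero set. Let $\rho$ be the half sum of the positive roots. The spaces $R_{(\rho,\rho,0)}$, $R_{(0,\rho,\rho)}$ and $R_{(\rho,0,\rho)}$ are lines. Let $\sigma$ be the product of generators of these lines, and $\Delta=\operatorname{div}\sigma$.

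**Theorem 1.**

1. *Each nonempty $X_{\le\mathbf v}\cap X^\natural$ is normal of pure dimension $\ell(\mathbf v)$, with rational singularities. The subset $X_{\mathbf v}\cap X^\natural$ is smooth and dense in it.*
2. *The pair $(\mathcal Y,\Delta)$ is log canonical, and $\hat F$ is one of its centers for every face $F$.*
3. *For every union of faces $Z$, the ring $R/I_Z$ is seminormal.*
4. *For every union of faces $Z$ and every regular $\lambda$, the restriction map*
$$R_\lambda\longrightarrow \mathrm H^0(Z\cap X^{\rm ss}(\lambda),\mathcal L_\lambda)^G$$
*is surjective.*

The smallest faces play the role of the $T$-fixed points, and they reach the whole cone.

**Theorem 2.**

1. *Let $\lambda$ be dominant and let $x^1,\dots,x^n$ be rigid points. Assume that the $\bar x^j$ have distinct closed orbits in $X_\lambda^{\rm ss}$, and that their stabilizers act trivially on the corresponding fibers of $\mathcal L_\lambda$. Then elements of $R_\lambda$ take arbitrary values at $x^1,\dots,x^n$. In particular $\dim R_\lambda\ge n$.*
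2. *If $\lambda$ is generic, every face which meets $X^{\rm ss}(\lambda)$ contains a rigid $\lambda$-stable point. Such a point satisfies $\ell(\mathbf v)=2N+r$.*

The PRV theorem follows from the first assertion (see 4.3). We also obtain components by a purely combinatorial recipe. Let $(T_w)$ be the standard basis of the Iwahori–Hecke algebra of $W$.

**Theorem 3.** *Assume that $T_e$ occurs in $T_{v_1}T_{v_2}T_{v_3}$. Let $u_1,u_2,u_3$ be dominant weights such that the three weights $\lambda_i=u_i-v_iu_{i+1}$ are strictly dominant. Then $\lambda\in\mathrm{LR}(G)$.*

**Saturation along a face.**

**Theorem 4.** *Let $G$ be simple, $F$ a face, and $\lambda$ a dominant triple with $\sum\lambda_i\in Q$. Assume that $R_{k\lambda}\not\subset I_F$ for some $k\geq1$. Then $R_{d\lambda}\not\subset I_F$ for some $d$ dividing a coefficient of the highest root.*

Thus $d=1$ in type A, $d\le2$ for the classical groups, and $d\le6$ in general. Theorem 4 does not settle the Kapovich–Millson conjecture, which predicts $d=1$ for $F=X^\natural$ in every simply laced type. I have not been able to prove that conjecture.

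**Earlier work.** Without conditions on positions, saturation is due to Knutson–Tao [KT] in type A and was recently obtained in type D in [OAI]. Kapovich–Millson [KM] proved that the square of the least common multiple of the coefficients of the highest root is a saturation factor. Belkale–Kumar [BK] and Sam [Sa] obtained the factor 2 for symplectic and special orthogonal groups.

A condition on one pair of flags corresponds to the Kostant–Kumar modules used in [Ku1, Ku2]. Their saturation was proved for certain permutations in [KRV]. Other extensions of the PRV theorem are given in [MPR].

The coordinates of Section 3 are Lusztig's [Lu]. Their logarithmic volume form appears in [Ri], and configurations of decorated flags are treated as log Calabi–Yau varieties in [GS]. Producing strata by intersecting components of an anticanonical divisor follows [KLS]. The inputs here are the transversality of a closed chain and the use of the Ambro–Fujino seminormality theorem to extract roots of tensor invariants.

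## 2 GIT cones

### 2.1 Definitions

Set $A=G/U$ and $\hat A=\operatorname{Spec}\mathbb C[A]$. The ring $\mathbb C[A]=\bigoplus V_\mu^*$ is finitely generated and factorial. For any strictly dominant $\mu$, the complement of $A$ in $\hat A$ is the zero set of $V_\mu^*$.

We have $R=\mathbb C[A^3]^G$, so $\mathcal Y$ is a normal affine variety. Consider the quotient map $\pi:\hat A^3\to\mathcal Y$ and the $T^3$-bundle $p:A^3\to X$. Let $\mathcal Y^\natural$ be the open set on which some homogeneous element of regular degree does not vanish. Then
$$\pi^{-1}(\mathcal Y^\natural)=p^{-1}(X^\natural).$$

**Lemma 1.** *Let $\lambda$ be dominant and let $Z$ be a closed $G$-stable subset of $X_\lambda^{\rm ss}$. Then $R_{k\lambda}\to\mathrm H^0(Z,\mathcal L_{k\lambda})^G$ is surjective for all large $k$.*

**Proof.** Let $S$ be the image of $\bigoplus_kR_{k\lambda}$ in $S'=\bigoplus_k\mathrm H^0(Z,\mathcal L_{k\lambda})^G$. The nonvanishing locus of an invariant $f$ of positive degree is affine. Since $G$ is reductive, every element of $S'$ lies in $S$ after multiplication by a power of $f$. Hence $S'/S$ embeds in the local cohomology module $\mathrm H^1_{S_+}(S)$, which vanishes in large degree. $\square$

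### 2.2 Transversality

For $x\in X$, let $\mathfrak u_i$ be the nilradical of the Borel subalgebra fixing $x_i$.

**Lemma 2.** *If $x\in X^\natural$, then $\mathfrak u_1\cap\mathfrak u_2\cap\mathfrak u_3=0$.*

**Proof.** The points where the intersection is nonzero form a closed $G$-stable set. If it meets $X^{\rm ss}(\mu)$, with $\mu$ regular, it contains an orbit which is closed in $X^{\rm ss}(\mu)$. This orbit is affine, so its stabilizer is reductive by Matsushima's theorem. The stabilizer also lies in a Borel subgroup, so its identity component is a torus. Its Lie algebra then has no nonzero nilpotent element, a contradiction. $\square$

Stabilizers in $A^3$ are unipotent, so Lemma 2 shows that $G$ acts freely on $p^{-1}(X^\natural)$. By Luna's slice theorem, $\pi$ is a principal $G$-bundle over $\mathcal Y^\natural$.

**Lemma 3.** *The following morphism is smooth:*
$$\Psi:G^3\times X^\natural\longrightarrow\big((G/B)^2\big)^3,\qquad (g,x)\longmapsto(g_ix_i,\,g_ix_{i+1})_{i=1,2,3}.$$

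**Proof.** By equivariance, it suffices to show that the differential is surjective at $(1,x)$. The Killing form identifies the cotangent space of $G/B$ at $x_i$ with $\mathfrak u_i$. A covector on the target is thus a family $(\xi_i,\eta_i)\in\mathfrak u_i\times\mathfrak u_{i+1}$.

Assume that it kills the image of the differential. The $i$-th copy of $G$ gives $\xi_i+\eta_i=0$. Moving $x_i$ gives $\xi_i+\eta_{i-1}=0$. Hence $\xi_1=\xi_2=\xi_3$, and this element is zero by Lemma 2. $\square$

The inverse image of $\prod\overline{\mathcal O_{v_i}}$ under $\Psi$ is $G^3\times(X_{\le\mathbf v}\cap X^\natural)$. Each $\overline{\mathcal O_v}$ is a bundle of Schubert varieties of codimension $N-\ell(v)$. It is therefore normal with rational singularities [BrK, Chapter 3]. Codimension, these two properties, and the smoothness and density of the open orbit are preserved by smooth pullback. This proves Theorem 1(1).

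### 2.3 Stabilizers

**Lemma 4.** *Let $G$ be simple and let $\lambda$ be dominant with $\sum\lambda_i\in Q$. The stabilizer of a point $y\in X_\lambda^{\rm ss}$ acts on the fiber of $\mathcal L_\lambda$ by a character whose order divides a coefficient of the highest root.*

**Proof.** Since $y$ is semistable, this character $\chi$ has finite, hence cyclic, image. Choose $g\in G_y$ such that $\chi(g)$ generates the image. After taking the semisimple part and conjugating, we may assume that $g\in T$.

Let $H$ be the connected centralizer of $g$, with root system $\Phi_H$ and center $Z_H$. Each coordinate of $y$ is fixed by $g$, so it lies in an orbit $Hw_iP_i/P_i$. Hence $Z_H$ fixes $y$, and $\chi$ restricts to $Z_H$ as
$$\beta=-\sum w_i\lambda_i\in Q.$$
As $\chi$ has finite image, $\beta$ lies in the rational span of $\Phi_H$. Its class in $Q/\mathbb Z\Phi_H$ is therefore torsion.

By the Borel–de Siebenthal description of centralizers, $\Phi_H$ has, up to conjugacy, a basis which is a proper subset of the extended Dynkin diagram. The lattice $Q$ is generated by the nodes of that diagram, with the single relation $\sum m_j\alpha_j=0$. Here $m_0=1$ and the other $m_j$ are the coefficients of the highest root. So the torsion of $Q/\mathbb Z\Phi_H$ has order $m$, the greatest common divisor of the $m_j$ attached to the omitted nodes. Thus $m\beta\in\mathbb Z\Phi_H$ and $\chi(g)^m=1$. $\square$

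## 3 A logarithmic volume form

### 3.1 A torus chart

For each fundamental weight $\omega_k$, let $\delta_k\in\mathbb C[A\times A]^G$ be the function given by the pairing between $V_{\omega_k}$ and its dual. The $\delta_k$ are reduced equations of the $r$ prime divisors on which the two flags fail to be opposite. Set $\delta=\prod\delta_k$. It has degree $(\rho,\rho)$, and we may take
$$\sigma=\delta(a_1,a_2)\,\delta(a_2,a_3)\,\delta(a_3,a_1).$$
The $3r$ factors of $\sigma$ are distinct primes of $\mathbb C[A^3]$, hence of $R$.

Let $\mathcal Y_i\subset\mathcal Y$ be the open set where $\delta(a_{i-1},a_i)\delta(a_i,a_{i+1})\ne0$. The union of the three $\mathcal Y_i$ has a complement of codimension at least two. Let $\dot w_0$ represent the longest element of $W$. By the Bruhat decomposition,
$$(g,u,t,t')\longmapsto g\cdot(ut\dot w_0U,\ t'\dot w_0U,\ U)$$
is an isomorphism from $G\times U\times T^2$ onto $\pi^{-1}(\mathcal Y_3)$. So $\mathcal Y_3\simeq U\times T^2$.

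Choose a reduced word $(i_1,\dots,i_N)$ for $w_0$ and simple root vectors $e_i$. Write
$$u=\exp(c_1e_{i_1})\cdots\exp(c_Ne_{i_N}).\tag{1}$$
This defines a birational morphism from the torus $\mathbb T=(\mathbb C^*)^N\times T^2$ to $\mathcal Y$. Thus $R\subset\mathbb C[\mathbb T]$. The group $T^3$ acts by rescaling the coordinates, so each Laurent monomial has a degree compatible with the grading of $R$.

Let $\omega$ be a nonzero invariant volume form on $\mathbb T$, viewed as a rational form on $\mathcal Y$.

**Lemma 5.** *On $\mathcal Y$ we have $\operatorname{div}\omega=-\Delta$.*

**Proof.** The $G$-invariant volume form of $A$ has degree $2\rho$, and $\sigma$ has degree $(2\rho,2\rho,2\rho)$. The volume form of $A^3$ divided by $\sigma$ is therefore invariant under $G\times T^3$. Over each $\mathcal Y_i$, the map $\pi$ is a principal bundle. Dividing by a Haar form of $G$ gives a $T^3$-invariant form $\omega'$ on $\bigcup\mathcal Y_i$, with divisor $-\Delta$. We show that $\omega'$ is proportional to $\omega$.

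The units of $U\times T^2$ are multiples of characters of $T^2$. By invariance, $\omega'$ is therefore the product of an invariant form on $T^2$ and
$$\omega_U=\frac{du}{\delta(u\dot w_0U,\dot w_0U)} .$$
Embed $U$ in $G/B^-$, where $B^-$ is the opposite Borel subgroup. Then $\operatorname{div}\omega_U=-\partial^+-\partial^-$, where $\partial^+$ and $\partial^-$ are the complements of the open orbits of $B$ and $B^-$.

Let $f:\tilde Z\to G/B^-$ be the Bott–Samelson resolution attached to our word, with boundary divisors $D_1,\dots,D_N$. It is an isomorphism over the open $B^-$-orbit, whose inverse image is the complement of $\bigcup D_j$. Hence
$$\operatorname{div}f^*\omega_U=-f^*\partial^++\sum n_jD_j$$
for some integers $n_j$. The $D_j$ form a basis of the Picard group, and the canonical class is $-f^*\partial^+-\sum D_j$ [BrK, §2.2]. So all the $n_j$ are equal to $-1$.

Formula (1) is the restriction of $f$ to an open chart $\mathbb C^N$. This chart avoids $f^*\partial^+$, and $D_j$ has equation $c_j=0$ in it. Thus $f^*\omega_U$ is a constant multiple of $\bigwedge dc_j/c_j$. $\square$

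### 3.2 Log canonical centers

By Lemma 5, $K_{\mathcal Y}+\Delta\sim0$, and a prime divisor $E$ over $\mathcal Y$ has discrepancy $\operatorname{ord}_E\omega$. The invariant form of a torus has at most a simple pole along any divisor on any birational model, and it has a pole exactly along the toric divisors. So $(\mathcal Y,\Delta)$ is log canonical. Its *centers*, the images of the divisors of discrepancy $-1$, are the centers of those toric valuations of $\mathbb T$ which are nonnegative on $R$. We count $\mathcal Y$ itself as a center.

We use the following result of Ambro and Fujino ([Am], [Fu, Theorem 9.1]).

**Theorem 5.** *A log canonical pair has finitely many centers. An intersection of centers is a union of centers. Any union of centers, with its reduced structure, is seminormal.*

Recall that a reduced ring is seminormal if every solution of $b^3=c^2$ has the form $(b,c)=(a^2,a^3)$.

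**Lemma 6.** *Let $C\subset\mathcal Y$ be a union of centers and let $s$ be a regular function on a dense open subset of $C$. If $s^k\in\mathbb C[C]$ for all large $k$, then $s\in\mathbb C[C]$.*

**Proof.** Let $k\ge1$ and assume that $s^j\in\mathbb C[C]$ for all $j>k$. By seminormality, there is $a\in\mathbb C[C]$ with $a^2=s^{2k}$ and $a^3=s^{3k}$. Then $a=s^k$ wherever $s$ is defined. We conclude by descending induction on $k$. $\square$

**Lemma 7.** *The centers which meet $\mathcal Y^\natural$ are exactly the $\hat F$, for $F$ a face.*

**Proof.** Let $D$ be the complement of the open $G^3$-orbit in $((G/B)^2)^3$, and let $\Omega$ be the image of $\Psi$. The set $\Omega$ is open and $G^3$-stable.

By 2.2, the variety $G^3\times p^{-1}(X^\natural)$ has smooth surjective maps to $\mathcal Y^\natural$ and to $\Omega$. The divisors $\Delta$ and $D$ have the same pullback to it. Log canonicity is local in the smooth topology, and the centers of a smooth pullback are the components of the inverse images of the centers. Hence $(\Omega,D)$ is log canonical, and it remains to show that its centers are the orbit closures.

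There are finitely many centers, so they are stable under $G^3$. As there are finitely many orbits, they are orbit closures.

For the converse we use induction on the codimension. Orbit closures of codimension one are components of $D$. Let $\mathbf v$ index an orbit of $\Omega$ of codimension at least two. A Bruhat interval of length two has two middle elements, so $\mathbf v$ is covered by two distinct elements of $W^3$. Its orbit closure is a component of the intersection of theirs, and is thus a center by Theorem 5. $\square$

**Lemma 8.** *Let $C$ be a center and $\lambda$ a dominant triple with $\mathbb C[C]_{k\lambda}\neq0$ for some $k\ge1$. Then there is a center $C'\subset C$ such that $\dim\mathbb C[C']_{k\lambda}\le1$ for all $k$, with equality for some $k\geq 1$.*

**Proof.** Choose finitely many nonconstant homogeneous generators of $R$. Let $\Gamma$ be the rational polyhedral cone spanned by the exponents of their Laurent monomials. It contains all exponents of all elements of $R$.

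A toric valuation is nonnegative on $R$ if and only if the corresponding linear form is nonnegative on $\Gamma$. Such a form cuts out a face $\Gamma'$ of $\Gamma$, and every face arises in this way. The ideal of the center consists of the elements of $R$ having no exponent in $\Gamma'$.

Let $\Gamma_C$ be a face defining $C$. Its points of degree $\lambda$ form a nonempty polyhedron. This polyhedron is bounded because the generators have nonzero dominant degrees. Let $m$ be one of its vertices, $\Gamma'$ the smallest face of $\Gamma$ containing $m$, and $C'\subset C$ the corresponding center.

The point $m$ is extremal in the polyhedron and lies in the relative interior of $\Gamma'$. It is therefore the only point of degree $\lambda$ in $\Gamma'$. Hence the coefficient of the exponent $km$ embeds $\mathbb C[C']_{k\lambda}$ in $\mathbb C$.

Finally, write $m=\sum a_jm_j$, where the $a_j$ are nonnegative rational numbers and $m_j\in\Gamma'$ is an exponent of a generator $f_j$. No $f_j$ vanishes identically on the irreducible variety $C'$. For $k$ clearing denominators, $\prod f_j^{ka_j}$ is a nonzero element of $\mathbb C[C']_{k\lambda}$. $\square$

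## 4 The main theorem

**4.1 — Proof of Theorem 1.** Assertion 1 was proved in 2.2. Assertion 2 follows from Lemmas 5 and 7, and Assertion 3 then follows from Theorem 5.

For Assertion 4, discard the faces of $Z$ which do not meet $X^{\rm ss}(\lambda)$. Let $s$ be an invariant section of $\mathcal L_\lambda$ on $Z\cap X^{\rm ss}(\lambda)$. Since $\pi$ is a principal bundle over $\mathcal Y^\natural$, we can view $s$ as a function of degree $\lambda$ on a dense open subset of $\hat Z$. By Lemma 1, $s^k\in\mathbb C[\hat Z]$ for all large $k$. By Lemma 6, $s\in\mathbb C[\hat Z]$. Thus $s$ is the restriction of an element of $R_\lambda$. $\square$

**4.2 — Proof of Theorem 2.** Since $x^j$ is rigid, the closure of its orbit in $X^\natural$ is a face. Let $Z$ be the union of these faces. The orbits of the $\bar x^j$ are closed in $X_\lambda^{\rm ss}$ and distinct, so no $x^j$ lies in the closure of the orbit of another. The orbits $Gx^j$ are thus disjoint and open in $Z$, with dense union.

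Prescribe a value at each $x^j$. By the assumption on stabilizers, these values define an invariant section $s$ on $\bigcup G\bar x^j$. By Lemma 1, $s^k$ comes from $R_{k\lambda}$ for all large $k$. Pull $s$ back to $\bigcup Gx^j$ and apply Lemma 6 to $\hat Z$. This proves the first assertion.

Now let $\lambda$ be generic and let $F$ be a face meeting $X^{\rm ss}(\lambda)$. Apply Lemma 8 to $\hat F$. The center $C'$ meets $\mathcal Y^\natural$, so by Lemma 7 it is $\hat F'$ for a face $F'\subset F$. The nonempty set $F'\cap X^{\rm ss}(\lambda)$ maps to a single point of the GIT quotient. As $\lambda$ is generic, this set is one stable orbit. The orbit is open in $F'$, so its points are rigid. Theorem 1(1) gives $\ell(\mathbf v)=\dim G=2N+r$. $\square$

**4.3 — The PRV components.** Assume that $\sum w_i\lambda_i=0$. Perturb the three vectors $w_i\lambda_i$ to regular rational vectors with sum zero. After changing each $w_i$ by an element of the stabilizer of $\lambda_i$, we get a regular triple $\mu$ with $\sum w_i\mu_i=0$. Set $x=(w_1B,w_2B,w_3B)$.

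A $T$-fixed point at which $T$ acts trivially on an ample linearized bundle is a zero of the moment map. It is therefore semistable with closed orbit. This applies to $x$ for $\mu$, so $x\in X^\natural$. It also applies to $\bar x$ for $\lambda$.

No root has the same sign on the three $w_i\mu_i$. Each root hyperplane thus separates exactly two of the three pairs of chambers. So $\ell(\mathbf v)=2N=\dim Gx$, and $x$ is rigid.

The stabilizer of $\bar x$ is an intersection of parabolic subgroups containing $T$, hence is connected. It acts trivially on the fiber because $T$ does. Theorem 2 now gives $R_\lambda\ne0$.

**4.4 — Proof of Theorem 3.** Over $\mathbb F_q$, the coefficient of $T_e$ counts the points of $X_{\mathbf v}$ with $x_1=B$. This set is an intersection of two Schubert cells, and it has a Deodhar decomposition into products of affine spaces and tori which does not depend on the field. So $X_{\mathbf v}$ is nonempty over $\mathbb C$.

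For a dominant weight $u$, the extremal coordinate of weight $vu$ is a $B$-eigenvector on $\overline{BvB/B}$ which does not vanish on the open cell. It induces an invariant section of $\mathcal L_{(-vu,u)}$ on $\overline{\mathcal O_v}$, nowhere zero on $\mathcal O_v$. Multiply these sections for the three pairs $(v_i,u_{i+1})$. We get an invariant section $s$ of $\mathcal L_\lambda$ on $X_{\le\mathbf v}$, nowhere zero on $X_{\mathbf v}$.

Since $\mathcal L_\lambda$ is ample and $G$ is reductive, a power of $s$ extends to an invariant on $X$. Hence $X_{\mathbf v}\subset X^{\rm ss}(\lambda)$. By Theorem 1(4), the restriction of $s$ to the semistable locus extends to an element of $R_\lambda$, which is nonzero. $\square$

**4.5 — Proof of Theorem 4.** We may assume $\lambda\neq0$. Apply Lemma 8 to $\hat F$, and set
$$\Sigma=\{k\ge0:\mathbb C[C']_{k\lambda}\ne0\}.$$
This is a nonzero semigroup. Let $d$ be its greatest common divisor.

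For large $k\in\Sigma$, let $s$ be the quotient of nonzero elements of $\mathbb C[C']$ of degrees $(k+d)\lambda$ and $k\lambda$. The graded pieces along $\lambda$ have dimension at most one. So $s^j$ spans $\mathbb C[C']_{jd\lambda}$ whenever $jd\in\Sigma$, which holds for all large $j$. Lemma 6 gives $d\in\Sigma$. As $C'\subset\hat F$, we get $R_{d\lambda}\not\subset I_F$.

It remains to bound $d$. The graded ring $\bigoplus_k\mathbb C[C']_{k\lambda}$ defines a point of $X_\lambda^{\rm ss}/\!/G$. Let $y$ belong to the closed orbit above it. Then $k\in\Sigma$ if and only if some element of $R_{k\lambda}$ is nonzero at $y$.

Let $e$ be the order of the character of $G_y$ on the fiber of $\mathcal L_\lambda$. Every element of $\Sigma$ is a multiple of $e$. By Lemma 1, every large multiple of $e$ belongs to $\Sigma$. Thus $d=e$, and Lemma 4 concludes the proof. $\square$

## References

[Am] F. Ambro, *Basic properties of log canonical centers*, in Classification of Algebraic Varieties, EMS, 2011.

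[BK] P. Belkale, S. Kumar, *Eigencone, saturation and Horn problems for symplectic and odd orthogonal groups*, J. Algebraic Geom. 19 (2010).

[BrK] M. Brion, S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, 2005.

[Fu] O. Fujino, *Fundamental theorems for the log minimal model program*, Publ. RIMS 47 (2011).

[GS] A. Goncharov, L. Shen, *Geometry of canonical bases and mirror symmetry*, Invent. Math. 202 (2015).

[KLS] A. Knutson, T. Lam, D. Speyer, *Projections of Richardson varieties*, J. Reine Angew. Math. 687 (2014).

[KM] M. Kapovich, J. Millson, *A path model for geodesics in Euclidean buildings and its applications to representation theory*, Groups Geom. Dyn. 2 (2008).

[KRV] M. S. Kushwaha, K. N. Raghavan, S. Viswanath, *The saturation problem for refined Littlewood–Richardson coefficients*, Sém. Lothar. Combin. 85B (2021).

[KT] A. Knutson, T. Tao, *The honeycomb model of $GL_n(\mathbb C)$ tensor products I*, J. Amer. Math. Soc. 12 (1999).

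[Ku1] S. Kumar, *Proof of the Parthasarathy–Ranga Rao–Varadarajan conjecture*, Invent. Math. 93 (1988).

[Ku2] S. Kumar, *A refinement of the PRV conjecture*, Invent. Math. 97 (1989).

[Lu] G. Lusztig, *Total positivity in reductive groups*, in Lie Theory and Geometry, Birkhäuser, 1994.

[Ma] O. Mathieu, *Construction d'un groupe de Kac–Moody et applications*, Compositio Math. 69 (1989).

[MPR] P.-L. Montagard, B. Pasquier, N. Ressayre, *Two generalizations of the PRV conjecture*, Compositio Math. 147 (2011).

[OAI] OpenAI, *Tensor saturation for even spin groups*, preprint, 2026.

[Ri] K. Rietsch, *A mirror symmetric construction of $qH^*_T(G/P)_{(q)}$*, Adv. Math. 217 (2008).

[Sa] S. Sam, *Symmetric quivers, invariant theory, and saturation theorems for the classical groups*, Adv. Math. 229 (2012).
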